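\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}

\theoremstyle{change}
\newtheorem{definition}{Definition:}[section]
\newtheorem{proposition}[definition]{Proposition:}
\newtheorem{theorem}[definition]{Theorem:}
\newtheorem{lemma}[definition]{Lemma:}
\newtheorem{corollary}[definition]{Corollary:}
{\theorembodyfont{\rmfamily}\newtheorem{remark}[definition]{Remark:}}

\newenvironment{proof}{{\bf Proof:}}{\qquad \hspace*{\fill} $\Box$}

\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Lef}{\operatorname{Lef}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tm}{\times}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}

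\begin{document}

\title{Transitivity of Anosov Diffeomorphisms\\ on Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Smale's transitivity problem for Anosov diffeomorphisms in dimension four, the lowest dimension in which it is open. We prove that such a diffeomorphism is transitive, and even conjugate to an affine map of a flat manifold, whenever the entropies of its attractors and repellers exceed the mean growth rates of curves. Neither a pinching of the spectrum nor a condition on the manifold is required. We also show that transitivity is equivalent to the existence of closed two-forms which are positive on the stable and unstable bundles. The case of an attractor or repeller of small entropy remains open.
\end{abstract}

\section{Introduction}

An Anosov diffeomorphism is a diffeomorphism $f$ of a closed manifold $M$ whose derivative preserves a splitting $TM = E^s\oplus E^u$ into a uniformly contracted and a uniformly expanded subbundle. It is a problem going back to Smale \cite{Sma} whether every such map is transitive, and more generally whether it is conjugate to an affine map of an infranilmanifold. For flows the first question has a negative answer (cf.~Franks and Williams \cite{FWi}). For diffeomorphisms both answers are positive if one of the two bundles is a line bundle (cf.~Franks \cite{Fra}, Newhouse \cite{New}), which covers the dimensions two and three. In higher dimensions the known results restrict the manifold, assume an invariant geometric structure, or bound the Mather spectrum. Results of the first kind are due to Manning \cite{Man} and, for geometric four-manifolds, to Neofytidis \cite{Neo}. Examples of the second kind are Ghys' theorem \cite{Ghy} on complex surfaces and Micena's theorem \cite{Mic} on maps with Jacobian one along all periodic orbits. The third kind originates with Brin \cite{Bri} and Brin and Manning \cite{BMa}. To our knowledge, its strongest form is due to Nekrashevych \cite{Nek}: if all expansion rates lie in $[a_1,a_2]$ and all contraction rates in $[b_1,b_2]$, on a logarithmic scale, then $a_1/a_2 + b_1/b_2 > 1$ suffices.

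In this paper, we treat the first open case, $\dim E^s = \dim E^u = 2$, without any assumption of these three kinds. We compare the topological entropy $h(f|_{\Lambda})$ of a basic set $\Lambda$ with the numbers
\begin{equation*}
  \ell^{\pm} = \limsup_{n\rightarrow\infty}\frac{1}{n}\log\int_M\|\rmd f^{\pm n}\|,
\end{equation*}
which measure the mean growth of curves and are always strictly smaller than $h(f)$. We prove that $f$ is transitive if and only if
\begin{equation*}
  h(f|_{\Lambda}) > \ell^- \mbox{ for each attractor }\Lambda,\qquad h(f|_{\Lambda}) > \ell^+ \mbox{ for each repeller }\Lambda,
\end{equation*}
and that in this case $f$ is conjugate to an affine map of a flat manifold (Theorem \ref{thm_main}). In particular, $f$ is transitive if the entropies of its basic sets differ by less than the weakest rate of contraction and expansion. The same holds if the stable and unstable Jacobians are nearly constant, however far apart the individual rates are. We do not solve Smale's problem in dimension four completely, since we cannot exclude an attractor or a repeller which violates the above inequalities.

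The proof turns the hyperbolic splitting into two symplectic forms on $M$, one for each orientation. Relating hyperbolic dynamics and foliations to closed forms and currents is an idea of Ruelle and Sullivan \cite{RSu} and Sullivan \cite{Sul}. Adding closed forms which are positive on complementary plane fields goes back to Thurston \cite{Thu} (see also Bande and Kotschick \cite{BKo}). In our situation the dynamics forces the canonical classes to have symplectic area zero, so that theorems of Taubes \cite{Tau}, Bauer \cite{Bau} and Li \cite{Li} bound the Betti numbers of all finite covers of $M$. The remaining steps adapt arguments of Hirsch \cite{Hir}, Milnor \cite{Mil}, Dwyer and Fried \cite{DFr} and Manning \cite{Man}.

The material is arranged in the following way: Section \ref{sec_anosov} collects facts on Anosov diffeomorphisms and their growth rates, and Section \ref{sec_tools} the results on symplectic manifolds and algebraic tori that we need. In Section \ref{sec_forms} we construct the closed forms and the symplectic structures. In Section \ref{sec_main} we determine the homology of $M$, construct the conjugacy and derive the transitivity criteria.

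A word on notation: Manifolds are smooth, connected and Riemannian. Integrals of functions refer to the Riemannian volume. We write $b_i$ for the Betti numbers, $b^{\pm}$ for the positive and negative index of the intersection form, $\Lef$ for the Lefschetz number and $\T^4$ for $\R^4/\Z^4$. The letters $c,C$ denote positive constants which may change from line to line and never depend on the time $n$ or the point $x$.

\section{Anosov Diffeomorphisms}\label{sec_anosov}

Throughout, $f$ is a $C^1$ Anosov diffeomorphism of a closed four-manifold $M$ with $\dim E^s = \dim E^u = 2$. The facts in the first subsection are classical; see Bowen \cite{Bow} or Katok and Hasselblatt \cite{KHa}.

\subsection{Basic Sets}

The map $f$ is expansive and has the shadowing property, and periodic pseudo-orbits are shadowed by periodic orbits. Its nonwandering set is the closure of the periodic points. It is a finite disjoint union of compact invariant transitive sets, the \emph{basic sets}. A basic set is an \emph{attractor} if it attracts one of its neighborhoods, and a \emph{repeller} if it is an attractor of $f^{-1}$. Each nonempty open set contains a point whose forward orbit converges to an attractor. The map $f$ is transitive iff there is only one basic set, which then equals $M$.

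After passing to a suitable iterate, all basic sets are mixing, and then
\begin{equation}\label{eq_count}
  c\,\rme^{nh(f)} \leq \#\Fix(f^n) \leq C\rme^{nh(f)} \quad\mbox{for all large } n.
\end{equation}
If $E^s$ and $E^u$ are oriented and $f$ preserves both orientations, then each fixed point of $f^n$ has index $(-1)^{\dim E^u} = 1$. Hence,
\begin{equation}\label{eq_lef}
  \Lef(f^n) = \#\Fix(f^n).
\end{equation}

We also use two facts about a hyperbolic automorphism $L$ of $\T^4$. If $f$ has a fixed point and $p:\pi_1(M)\rightarrow\Z^4$ is a homomorphism with $p\circ f_* = L\circ p$, then $p$ is induced by a continuous map $\pi:M\rightarrow\T^4$ with $\pi\circ f = L\circ\pi$ (cf.~\cite{Fra}). Moreover, each homeomorphism of $\T^4$ that commutes with $L$ is affine (cf.~Walters \cite{Wal}).

\subsection{Growth Rates}

For $n\geq1$ we put
\begin{equation*}
  J^u_n(x) := \left|\det(\rmd f^n)|_{E^u_x}\right|,\qquad J^s_n(x) := \left|\det(\rmd f^{-n})|_{E^s_x}\right|.
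\end{equation*}
Both functions tend to infinity uniformly. The weakest rates of contraction and expansion are the positive numbers
\begin{equation*}
  \chi^s := -\lim_{n\rightarrow\infty}\frac{1}{n}\log\max_x\left\|\rmd f^n|_{E^s_x}\right\|,\qquad
  \chi^u := -\lim_{n\rightarrow\infty}\frac{1}{n}\log\max_x\left\|\rmd f^{-n}|_{E^u_x}\right\|.
\end{equation*}
The derivative preserves the decomposition
\begin{equation}\label{eq_bivectors}
  \textstyle\bigwedge^2TM = \bigwedge^2E^u \oplus (E^u\wedge E^s) \oplus \bigwedge^2E^s.
\end{equation}
Since $\|\rmd f^n|_{E^u}\| = o(J^u_n)$, the norm of $\rmd f^n$ on the second summand is $o(J^u_n)$, and on the third one it is $o(1)$, uniformly on $M$. In particular, on planes close to $E^u$ the map $\rmd f^n$ multiplies areas by a factor between $cJ^u_n$ and $CJ^u_n$.

Let $B_n(x,\delta)$ be the set of points whose orbits stay within distance less than $\delta$ of the orbit of $x$ at the times $0,\ldots,n$. For each sufficiently small $\delta>0$ we have the volume lemma
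\begin{equation}\label{eq_volume}
  c \leq \int_{B_n(x,\delta)}J^u_n \leq C.
\end{equation}
Indeed, foliate a neighborhood of $x$ smoothly by discs $D$ almost tangent to $E^u$. The integral of $J^u_n$ over $D\cap B_n(x,\delta)$ is comparable to the area of $f^n(D\cap B_n(x,\delta))$. By the graph transform, this area is bounded above for all $D$, and bounded below for those $D$ which pass within distance $c\delta$ of $x$. Fubini's theorem gives \eqref{eq_volume}.

\begin{lemma}\label{lem_growth}
The following assertions hold, as do their counterparts for $f^{-1}$:
\begin{enumerate}
\item[(i)] $\int_M\|\rmd f^{-n}\| = \int_M\|\bigwedge^3\rmd f^n\| \leq C\int_M J^u_n\,\|\rmd f^n|_{E^s}\|$.
\item[(ii)] $\ell^- \leq h(f) - \chi^s$.
\item[(iii)] For each nonempty open set $B\subset M$ there is an attractor $\Lambda$ with
\begin{equation*}
  \liminf_{n\rightarrow\infty}\frac{1}{n}\log\int_BJ^u_n \geq h(f|_{\Lambda}).
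\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
An isomorphism $T$ of four-dimensional Euclidean spaces satisfies $\|\bigwedge^3T\| = |\det T|\,\|T^{-1}\|$. Thus the equality in (i) is a change of variables. The inequality follows from $\bigwedge^3TM = (\bigwedge^2E^u\wedge E^s)\oplus(E^u\wedge\bigwedge^2E^s)$.

For each $\ep>0$ we can cover $M$ by at most $C\rme^{n(h(f)+\ep)}$ sets $B_n(x,\delta)$. Hence, \eqref{eq_volume} gives $\int_MJ^u_n\leq C\rme^{n(h(f)+\ep)}$, and (ii) follows from (i).

To prove (iii), take $y\in B$ whose forward orbit converges to an attractor $\Lambda$. Let $\delta$ be so small that $B$ contains the $2\delta$-ball around $y$ and $4\delta$ is an expansivity constant. Since $\Lambda$ is compact and transitive, there is $K$ such that each $z\in\Lambda$ can be reached from $y$ in $k(z)\leq K$ steps by a pseudo-orbit whose jumps are small enough for $\delta$-shadowing. This yields points $y_z$ with
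\begin{equation*}
  d(y_z,y)<\delta,\qquad d\bigl(f^{k(z)+j}(y_z),f^j(z)\bigr)<\delta \quad\mbox{for all } j\geq0.
\end{equation*}
Let $F\subset\Lambda$ be an $(n-K,4\delta)$-separated set of maximal cardinality. The function $k$ is constant on a subset with at least $\#F/(K+1)$ elements. For $z$ in this subset, the sets $B_n(y_z,\delta)$ are pairwise disjoint and contained in $B$. By expansivity, $\frac1n\log\#F$ converges to $h(f|_{\Lambda})$, so \eqref{eq_volume} implies the assertion.
\end{proof}

\section{Symplectic Manifolds and Algebraic Tori}\label{sec_tools}

This section contains the two external results on which the paper depends, and a consequence of the second one.

\subsection{Symplectic Four-Manifolds}

A symplectic four-manifold $(X,\omega)$ is oriented by $\omega\wedge\omega$. We write $c_1(\omega)$ for the first Chern class of a compatible almost complex structure. The first part of the next theorem is due to Taubes \cite{Tau}, the second one to Bauer \cite{Bau} and Li \cite{Li}.

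\begin{theorem}\label{thm_sw}
Let $(X,\omega)$ be a closed symplectic four-manifold.
\begin{enumerate}
\item[(i)] If $b^+\geq2$ and $c_1(\omega)\cdot[\omega] = 0$, then $c_1(\omega)$ is a torsion class.
\item[(ii)] If $c_1(\omega)$ is a torsion class, then $(b_1,b^+,b^-)$ is one of the triples
\begin{equation*}
  (0,3,19),\quad (0,1,9),\quad (2,1,1),\quad (3,2,2),\quad (4,3,3).
\end{equation*}
\end{enumerate}
\end{theorem}

\subsection{Invariant Subvarieties}

Let $H$ be a free abelian group of finite rank $r$. An automorphism $A$ of $H$ acts on the algebraic torus $\widehat{H} := \Hom(H,\C^*)$. The following theorem is due to Bergman \cite{Ber}.

\begin{theorem}\label{thm_bergman}
If $A$ preserves a closed subvariety $W\subset\widehat{H}$ with $0<\dim W<r$, then some iterate of $A$ preserves a subgroup of $H$ whose rank lies strictly between $0$ and $r$.
\end{theorem}

\begin{lemma}\label{lem_torsion}
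Assume that no eigenvalue of $A$ is a root of unity. If a closed subvariety $W\subset\widehat{H}$ is preserved by an iterate of $A$, then the torsion points in $W$ are Zariski dense in $W$.
\end{lemma}

\begin{proof}
By the assumption, the periodic points of $A$ in $\widehat{H}$ are exactly the torsion points. We use induction on $r$ and may assume that $W$ is irreducible. The assertion is clear if $W$ is a point or $W = \widehat{H}$. Otherwise, Theorem \ref{thm_bergman} provides a subgroup $H'$ of intermediate rank which is preserved by an iterate of $A$, and we may assume that $H/H'$ is free. Let $q:\widehat{H}\rightarrow\widehat{H'}$ be the restriction map. By induction, the torsion points are dense in the closure of $q(W)$. Hence, the union of the fibers $W\cap q^{-1}(t)$ over torsion points $t$ is dense in $W$. Each such fiber is the translate, by a torsion point, of a subvariety of $\ker q = \widehat{H/H'}$ which is preserved by an iterate of $A$. Again by induction, the torsion points are dense in the fiber.
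\end{proof}

\section{Closed Forms and Symplectic Structures}\label{sec_forms}

An iterate of $f$ lifts to any given finite cover of $M$, and on a suitable finite cover $E^s$ and $E^u$ are orientable. We borrow the following term from foliation theory.

\begin{definition}
The diffeomorphism $f$ is called \emph{taut} if on some finite cover of $M$, and for some orientations of $E^s$ and $E^u$, there are closed smooth two-forms $\alpha$ and $\beta$ such that $\alpha$ is positive on $E^u$ and $\beta$ is positive on $E^s$.
\end{definition}

In this section, we assume that $E^s$ and $E^u$ are oriented and that $f$ preserves both orientations. We write $\xi^s$ and $\xi^u$ for their positive unit bivectors and orient $M$ by $\xi^u\wedge\xi^s$.

\subsection{Existence of Closed Forms}

Choose smooth vector fields $X_1,\ldots,X_m$ that span each tangent space, and let $\phi_a$, $a\in\R^m$, be the time-one map of $\sum a_iX_i$. Let $\rho\geq0$ be a smooth function on $\R^m$ with integral one, $\rho(0)>0$ and small support. For a continuous differential form $\omega$ we put
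\begin{equation*}
  S\omega := \int_{\R^m}\rho(a)\,\phi_a^*\omega\,\rmd a.
\end{equation*}
Since $a\mapsto\phi_a(x)$ is a submersion near $0$, the operator $S$ has a smooth kernel. The image of the measure $\rho(a)\rmd a$ under this map has a density which is at most $C$ everywhere and at least $c$ on a ball $B(x,r_0)$ of fixed radius. Moreover, $S$ commutes with $\rmd$ and acts trivially on cohomology, and $S\omega$ converges uniformly to $\omega$ as the support of $\rho$ shrinks.

\begin{proposition}\label{prop_closed}
Assume that for each nonempty open set $B\subset M$ we have
\begin{equation}\label{eq_star}
  \int_M\|\rmd f^{-n}\| = o\left(\int_BJ^u_n\right) \quad\mbox{as } n\rightarrow\infty.
\end{equation}
Then there is a closed smooth two-form which is positive on $E^u$.
\end{proposition}

\begin{proof}
Take any smooth two-form $\alpha_0$ which is positive on $E^u$, and put $\alpha_n := S((f^n)^*\alpha_0)$. If the support of $\rho$ is small, the component of $(\rmd\phi_a)\xi^u$ in the first summand of \eqref{eq_bivectors} is at least $\frac12\xi^u$. By the estimates following \eqref{eq_bivectors}, for large $n$ we therefore obtain
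\begin{equation}\label{eq_lower}
  \alpha_n(\xi^u_x) \geq c\int_{\R^m}\rho(a)J^u_n(\phi_a(x))\,\rmd a \geq c\int_{B(x,r_0)}J^u_n.
\end{equation}
On the other hand, $\rmd\alpha_n = S((f^n)^*\rmd\alpha_0)$, and Lemma \ref{lem_growth}(i) gives
\begin{equation*}
  \|\rmd\alpha_n\|_{\infty} \leq C\int_M\left\|\textstyle\bigwedge^3\rmd f^n\right\| = C\int_M\|\rmd f^{-n}\|.
\end{equation*}
Let $G$ be the Green operator of the Hodge Laplacian and $\eta_n := \rmd^*G\,\rmd\alpha_n$. Then $\rmd\eta_n = \rmd\alpha_n$. As $\rmd^*G$ is bounded in the supremum norm,
\begin{equation}\label{eq_upper}
  \|\eta_n\|_{\infty} \leq C\int_M\|\rmd f^{-n}\|.
\end{equation}
There are finitely many nonempty open sets such that each ball $B(x,r_0)$ contains one of them. Hence, \eqref{eq_star}, \eqref{eq_lower} and \eqref{eq_upper} show that the closed form $\alpha_n-\eta_n$ is positive on $E^u$ for large $n$.
\end{proof}

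\subsection{Symplectic Forms for Both Orientations}

\begin{proposition}\label{prop_symplectic}
Assume that there are closed smooth two-forms $\alpha$ and $\beta$ on $M$ which are positive on $E^u$ and $E^s$, respectively. Then each finite cover of $M$ has Euler characteristic zero and first Betti number $3$ or $4$.
\end{proposition}

\begin{proof}
The proof has three steps.

\emph{Step 1.} We construct symplectic forms. For each sufficiently large $N$, the closed forms
\begin{equation*}
  \alpha' := (f^N)^*\alpha-\alpha,\qquad \beta' := (f^{-N})^*\beta-\beta
\end{equation*}
are positive on $E^u$ and $E^s$, respectively. Fix such an $N$ and put
\begin{equation*}
  \alpha_n := (f^n)^*\alpha',\qquad \beta_n := (f^{-n})^*\beta',\qquad \omega_{\pm} := \alpha_n\pm\beta_n.
\end{equation*}
Then $a_n := \alpha_n(\xi^u)$ is comparable to $J^u_n$. On the other two summands of \eqref{eq_bivectors}, $\alpha_n$ is $o(J^u_n)$ and $o(1)$, respectively. Furthermore,
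\begin{equation*}
  \alpha_n\wedge\alpha_n = (f^n)^*(\alpha'\wedge\alpha') = O(|\det\rmd f^n|) = o(J^u_n).
\end{equation*}
The symmetric statements hold for $\beta_n$ and $b'_n := \beta_n(\xi^s)$. Consequently,
\begin{equation*}
  (\omega_{\pm}\wedge\omega_{\pm})(\xi^u\wedge\xi^s) = \pm2a_nb'_n(1+o(1)),\qquad \omega_{\pm}(\xi^u) = a_n+o(1),
\end{equation*}
uniformly on $M$. We fix a large $n$. Then $\omega_+$ and $\omega_-$ are closed and nondegenerate, are positive on $E^u$, and induce opposite orientations of $M$. After applying $S$ with a sufficiently concentrated $\rho$, they are smooth and retain these properties and their cohomology classes.

\emph{Step 2.} We show that $c_1(\omega_{\pm})\cdot[\omega_{\pm}] = 0$. The bundle $E^u$ is a symplectic subbundle for $\omega_{\pm}$. Its symplectic complement is isomorphic to $E^s$, with the given orientation for $\omega_+$ and the opposite one for $\omega_-$. Thus
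\begin{equation*}
  c_1(\omega_{\pm}) = e(E^u)\pm e(E^s),
\end{equation*}
where $e$ is the Euler class. These classes are fixed by $f^*$. Since $f^*$ preserves the intersection form, each fixed class is orthogonal to the images of $(f^N)^*-1$ and $(f^{-N})^*-1$. These images contain $[\alpha_n]$ and $[\beta_n]$, which proves the claim.

\emph{Step 3.} We determine the Betti numbers. A unimodular lattice of rank at most two has a finite automorphism group. If $b_2(M)\leq2$, we could therefore choose $N$ such that $(f^N)^*$ is the identity on $H^2(M;\R)$. Then $\omega_+$ would be exact, which is impossible. Hence, $b_2(M)\geq3$, and $b^+\geq2$ for one of the two orientations. By Theorem \ref{thm_sw}, the corresponding form has a torsion first Chern class, and $(b_1,b^+,b^-)$ is $(0,3,19)$, $(3,2,2)$ or $(4,3,3)$. In the first case, the opposite orientation would have $b^+ = 19$, and Theorem \ref{thm_sw} applied to the other form would give a contradiction. So the Euler characteristic vanishes and $b_1\in\{3,4\}$.

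Each finite cover of $M$ again has Euler characteristic zero and a symplectic form with torsion first Chern class. Its first Betti number is at least $b_1(M)$, and it is at most $4$ by Theorem \ref{thm_sw}(ii).
\end{proof}

\section{Taut Anosov Diffeomorphisms and Transitivity}\label{sec_main}

Let $f_0$ be a taut Anosov diffeomorphism of a closed four-manifold $M_0$. By Proposition \ref{prop_symplectic}, there is a finite cover $M$ of $M_0$ with oriented bundles $E^s$ and $E^u$, Euler characteristic zero, and maximal first Betti number $r\in\{3,4\}$ among all finite covers. Then all finite covers of $M$ have the same Betti numbers as $M$. Passing to a further cover, we may assume that $\pi_1(M)$ is a characteristic subgroup of $\pi_1(M_0)$. Then $f_0$ lifts to a diffeomorphism $g$ of $M$, which normalizes the finite group $\Gamma$ of deck transformations. Let $f$ be an iterate of $g$ which commutes with $\Gamma$, has a fixed point, preserves the orientations of $E^s$ and $E^u$, and satisfies \eqref{eq_count}.

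Let $H\cong\Z^r$ be the quotient of $H_1(M;\Z)$ by its torsion subgroup, $A$ the automorphism of $H$ induced by $f$, and $\widetilde{M}\rightarrow M$ the cover with deck group $H$. For each nontrivial torsion character $\tau\in\widehat{H}$ we have
\begin{equation}\label{eq_acyclic}
  H_*(M;\C_{\tau}) = 0.
\end{equation}
Indeed, the complex homology of the finite cyclic cover defined by $\tau$ is the direct sum of the spaces $H_*(M;\C_{\sigma})$ over the powers $\sigma$ of $\tau$, and it has the same dimension as $H_*(M;\C)$.

The first lemma follows Hirsch \cite{Hir}.

\begin{lemma}\label{lem_roots}
No eigenvalue of $A$ is a root of unity.
\end{lemma}

\begin{proof}
Otherwise, some iterate $f^k$ fixes an epimorphism $H\rightarrow\Z$. Let $M'$ be the associated infinite cyclic cover and $t$ a generator of its deck group. By \eqref{eq_acyclic}, the cellular chain complex of $M'$ over $\C[t,t^{-1}]$ becomes acyclic when we put $t=-1$. Hence, $H_*(M';\C)$ is a torsion module and thus finite-dimensional. A lift $F$ of $f^k$ to $M'$ commutes with $t$, and the maps $F$, $F$ and $f^k$ act on the exact sequence
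\begin{equation*}
  \cdots\rightarrow H_i(M';\C)\xrightarrow{\,t-1\,}H_i(M';\C)\rightarrow H_i(M;\C)\rightarrow H_{i-1}(M';\C)\rightarrow\cdots.
\end{equation*}
Therefore $\Lef(f^k) = \Lef(F)-\Lef(F) = 0$. This contradicts \eqref{eq_lef}, because $f$ has a fixed point.
\end{proof}

\begin{proposition}\label{prop_acyclic}
We have $r=4$ and $H_i(\widetilde{M};\Q) = 0$ for all $i>0$.
\end{proposition}

\begin{proof}
Put $R := \Q[H]$ and $N_i := H_i(\widetilde{M};\Q)$. These are finitely generated $R$-modules. The union $W$ of their supports is a closed subvariety of $\widehat{H}$, and it is invariant under $A$, since $f$ lifts to $\widetilde{M}$. Let $\tau\in W$, and let $i$ be minimal such that $\tau$ lies in the support of $N_i$. Localizing at $\tau$ and using Nakayama's lemma, we find
\begin{equation*}
  H_i(M;\C_{\tau}) \cong N_i\otimes_R\C_{\tau} \neq 0.
\end{equation*}
By \eqref{eq_acyclic}, $W$ contains no nontrivial torsion point. Lemmas \ref{lem_torsion} and \ref{lem_roots} now give $W = \{1\}$. In particular, all $N_i$ are finite-dimensional over $\Q$.

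If $N$ is an $R$-module of finite dimension over $\Q$, then $\Ext^p_R(N,R)$ vanishes for $p\neq r$ and has the same dimension as $N$ for $p=r$. Let $C_*$ be the rational cellular chain complex of $\widetilde{M}$. Poincar\'e duality and the universal coefficient spectral sequence give isomorphisms of vector spaces
\begin{equation*}
  N_i \cong H^{4-i}_c(\widetilde{M};\Q) \cong H^{4-i}(\Hom_R(C_*,R)) \cong \Ext^r_R(N_{4-r-i},R).
\end{equation*}
Thus $\dim N_i = \dim N_{4-r-i}$. For $r=4$ this is the assertion.

Assume that $r=3$. Then $\dim N_1 = \dim N_0 = 1$, and $H$ acts trivially on $N_1$, because $W=\{1\}$. The covering $\widetilde{M}\rightarrow M$ has the natural exact sequence
\begin{equation*}
  \textstyle\bigwedge^2(H\otimes\Q)\rightarrow N_1\rightarrow H_1(M;\Q)\rightarrow H\otimes\Q\rightarrow0.
\end{equation*}
The map $H_1(M;\Q)\rightarrow H\otimes\Q$ is an isomorphism, so the first map is onto. It follows that $\bigwedge^2A$ has a rational eigenvalue, which is an algebraic unit and hence equals $\pm1$. The eigenvalues of $\bigwedge^2A$ are the numbers $\det A/\mu$, where $\mu$ is an eigenvalue of $A$. So $A$ has the eigenvalue $1$ or $-1$, contradicting Lemma \ref{lem_roots}.
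\end{proof}

Let $H'\subset H$ be an $A$-invariant subgroup of finite index. By Proposition \ref{prop_acyclic}, the rational homology of $\widetilde{M}/H'$ is naturally isomorphic to the exterior algebra of $H\otimes\Q$. Hence, each lift $F'$ of $f^n$ to $\widetilde{M}/H'$ satisfies
\begin{equation}\label{eq_det}
  \Lef(F') = \det(1-A^n) \neq 0.
\end{equation}

\begin{proposition}\label{prop_conjugacy}
The map $f_0$ is topologically conjugate to a hyperbolic affine diffeomorphism of a closed flat manifold.
\end{proposition}

\begin{proof}
We proceed in five steps.

\emph{Step 1.} We show that $A$ is hyperbolic, arguing as in Manning \cite{Man}. Let $\lambda$ be the product of the moduli of those eigenvalues of $A$ which lie outside the unit circle. By \eqref{eq_lef} and \eqref{eq_det},
\begin{equation*}
  \lambda^{-n}\,\#\Fix(f^n) = (1+o(1))\prod_{|\mu|=1}|1-\mu^n|,
\end{equation*}
where $\mu$ runs through the eigenvalues of $A$. Assume that the product is not empty. By Lemma \ref{lem_roots}, each sequence $(\mu^n)$ is equidistributed on the circle. So the right-hand side is bounded, has lower limit zero and has positive upper limit. This is incompatible with \eqref{eq_count}.

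Identify $H$ with $\Z^4$ and write $L$ for the automorphism of $\T^4$ given by $A$. We obtain a continuous map $\pi:M\rightarrow\T^4$ with $\pi\circ f = L\circ\pi$ and an $H$-equivariant lift $\widetilde{\pi}:\widetilde{M}\rightarrow\R^4$.

\emph{Step 2.} We show that $\pi$ maps $\Fix(f^n)$ bijectively onto $\Fix(L^n)$ for each $n\geq1$. Let $y\in\Fix(L^n)$. Choose a lift $\widetilde{y}$ of $y$, the lift $\widetilde{L}$ of $L^n$ that fixes $\widetilde{y}$, and the lift $F$ of $f^n$ to $\widetilde{M}$ with $\widetilde{\pi}\circ F = \widetilde{L}\circ\widetilde{\pi}$. By \eqref{eq_det}, the map induced by $F$ on $\widetilde{M}/(1-A^n)H$ has a fixed point. Writing the action of $H$ additively, we find $x\in\widetilde{M}$ and $k\in H$ with $F(x) = x+(1-A^n)k$. Then
\begin{equation*}
  F(x+k) = F(x)+A^nk = x+k.
\end{equation*}
Since $\widetilde{y}$ is the only fixed point of $\widetilde{L}$, we have $\widetilde{\pi}(x+k) = \widetilde{y}$. So $\pi$ maps $\Fix(f^n)$ onto $\Fix(L^n)$. Both sets have $\det(1-A^n)$ elements, and the claim follows. In particular, $\pi$ is injective on the set of all periodic points of $f$.

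\emph{Step 3.} Consider the compact $(f\tm f)$-invariant set
\begin{equation*}
  \RC := \{(x,x')\in M\tm M\ :\ \pi(x) = \pi(x')\}.
\end{equation*}
We show that each chain recurrent point of the restriction of $f\tm f$ to $\RC$ lies on the diagonal. Such a point lies on periodic pseudo-orbits in $\RC$ with arbitrarily small jumps. These are shadowed, arbitrarily closely, by orbits of pairs $(p,p')$ of periodic points. The $L$-orbits of $\pi(p)$ and $\pi(p')$ then stay close to each other, so $\pi(p) = \pi(p')$ by expansivity of $L$. By Step 2 we have $p=p'$, which proves the claim. In particular, all $\alpha$- and $\omega$-limit sets of points in $\RC$ are contained in the diagonal.

\emph{Step 4.} We prove that $f$ is transitive and that $\pi$ is a homeomorphism. By Step 2, the image of the nonwandering set under $\pi$ is all of $\T^4$. Since $L$ has a dense orbit, $\pi(\Lambda) = \T^4$ for some basic set $\Lambda$. If $x'$ is a point of any basic set $\Lambda'$, there is $x\in\Lambda$ with $(x,x')\in\RC$. The $\omega$-limit set of this pair lies in $\Lambda\tm\Lambda'$ and in the diagonal, so $\Lambda = \Lambda'$. Thus there is only one basic set, and $f$ is transitive.

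Now the diagonal is a chain transitive subset of $\RC$ which contains the $\alpha$- and $\omega$-limit sets of each point of $\RC$. Hence, each point of $\RC$ is chain recurrent within $\RC$. By Step 3, $\RC$ equals the diagonal. So $\pi$ is a continuous bijection and therefore a homeomorphism.

\emph{Step 5.} We return to $M_0$. The map $g$ and the elements of $\Gamma$ commute with $f$. Conjugating by $\pi$ turns them into homeomorphisms of $\T^4$ that commute with $L$, hence into affine maps. The finite group $\pi\Gamma\pi^{-1}$ acts freely and preserves a flat metric. So $\pi$ descends to a conjugacy between $f_0$ and an affine diffeomorphism of the flat manifold $\T^4/\pi\Gamma\pi^{-1}$. This map is hyperbolic, because one of its iterates lifts to $L$.
\end{proof}

We can now prove the criterion announced in the introduction. From here on, $f$ and $M$ are again as in Section \ref{sec_anosov}.

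\begin{theorem}\label{thm_main}
For a $C^1$ Anosov diffeomorphism $f$ of a closed four-manifold with $\dim E^s = \dim E^u = 2$, the following statements are equivalent:
\begin{enumerate}
\item[(i)] Each attractor of $f$ has topological entropy greater than $\ell^-$, and each repeller has topological entropy greater than $\ell^+$.
\item[(ii)] $f$ is taut.
\item[(iii)] $f$ is topologically conjugate to a hyperbolic affine diffeomorphism of a closed flat manifold.
\item[(iv)] $f$ is transitive.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). By Lemma \ref{lem_growth}(iii), condition \eqref{eq_star} holds for $f$ and for $f^{-1}$. This condition passes to iterates and to their lifts to finite covers. So we may apply Proposition \ref{prop_closed} to an orientation preserving lift of an iterate of $f$, and to its inverse, on a cover on which both bundles are oriented. This gives (ii). By Proposition \ref{prop_conjugacy}, (ii) implies (iii). Hyperbolic affine maps of tori, and hence of flat manifolds, are transitive, so (iii) implies (iv). Finally, if $f$ is transitive, then the whole manifold is the only attractor and the only repeller, and (i) follows from Lemma \ref{lem_growth}(ii).
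\end{proof}

Together with Lemma \ref{lem_growth}(ii) and the theorem of Franks and Newhouse, this yields a gap between the entropies of the basic sets of any counterexample to Smale's conjecture.

\begin{corollary}\label{cor_gap}
If an Anosov diffeomorphism $f$ of a closed four-manifold is not transitive, then it has an attractor of entropy at most $h(f)-\chi^s$ or a repeller of entropy at most $h(f)-\chi^u$. In particular, $f$ is transitive if all its basic sets have the same entropy.
\end{corollary}

The second consequence involves only the derivative of $f$. For $*\in\{s,u\}$ we put
\begin{equation*}
  \sigma^* := \limsup_{n\rightarrow\infty}\frac{1}{n}\log\frac{\max_xJ^*_n(x)}{\min_xJ^*_n(x)}.
\end{equation*}

\begin{corollary}\label{cor_jacobian}
If $\sigma^u<\chi^s$ and $\sigma^s<\chi^u$, then $f$ is transitive and topologically conjugate to a hyperbolic affine diffeomorphism of a closed flat manifold.
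\end{corollary}

\begin{proof}
For each nonempty open set $B$, Lemma \ref{lem_growth}(i) gives
\begin{equation*}
  \frac{\int_M\|\rmd f^{-n}\|}{\int_BJ^u_n} \leq C\,\frac{\max_xJ^u_n(x)}{\min_xJ^u_n(x)}\,\max_x\left\|\rmd f^n|_{E^s_x}\right\|,
\end{equation*}
and the right-hand side tends to zero. So \eqref{eq_star} holds for $f$, and in the same way for $f^{-1}$. As in the proof of Theorem \ref{thm_main}, it follows that $f$ is taut.
\end{proof}

\begin{remark}
Corollary \ref{cor_jacobian} places no bound on the ratio between the two expansion rates or between the two contraction rates. For instance, assume that all Lyapunov exponents of all invariant measures lie within $a/5$ of the values $-3a,-a,a,3a$, one exponent near each value. Then $\sigma^s,\sigma^u\leq4a/5\leq\chi^s,\chi^u$, and the corollary applies as soon as the deviations are strictly smaller than $a/5$. The pinching condition $a_1/a_2+b_1/b_2>1$ from the introduction fails for each such spectrum.
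\end{remark}

\begin{remark}
The non-transitive flow in \cite{FWi} is obtained by gluing an attractor to its own time reversal, and it has no other basic sets. By Corollary \ref{cor_gap}, no Anosov diffeomorphism in dimension four arises from a symmetric gluing of this type.
\end{remark}

\begin{remark}
The case left open can be described homologically. If $f$ is not taut, then by the Hahn--Banach argument of Sullivan \cite{Sul}, on each finite cover with oriented bundles there is a probability measure $\mu$ such that one of the two currents $\omega\mapsto\int\omega(\xi^u)\,\rmd\mu$ and $\omega\mapsto\int\omega(\xi^s)\,\rmd\mu$ is a boundary. By Theorem \ref{thm_main}, excluding such currents would settle both the transitivity and the classification problem in dimension four. We have not been able to do this without an assumption on the growth rates.
\end{remark}

\end{document}
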